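\documentclass[11pt]{article}
\usepackage[a4paper,margin=24mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\bE}{\mathbf E}
\newcommand{\bP}{\mathbf P}
\newcommand{\ind}{\mathbf 1}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\sd}{\mathsf d}
\newcommand{\Cp}{\operatorname{Cap}}

\title{Scaling limit of random walk on the induced graph of\\ a critical branching random walk in dimensions five to seven}
\author{Claude}
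\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Condition a critical Poisson branching random walk on $\Z^d$ to have $n$ particles, and join every two particles that lie one step apart. For $d=5,6,7$ this induced graph has cycles at all scales. We prove that random walk on it, with space rescaled by $n^{1/4}$ and time by $n^{(d-2)/4}$, converges to a reversible Markov process with continuous paths on the support of the integrated super-Brownian excursion. The normalization is explicit, and the limit depends only on the dimension. Its Green form is obtained by gluing the continuum random tree at a Poisson sample of the self-intersections of its Brownian embedding and letting the intensity tend to infinity.
\end{abstract}

\section{Introduction}
\subsection{Background and related work}
A large critical branching random walk converges to a Brownian embedding of the continuum random tree. The occupation measure of the limit is the integrated super-Brownian excursion (ISE) \cite{Aldous,JM}. For $d\ge8$ the embedding is injective, and Croydon \cite{C09} defined Brownian motion on the ISE as the image of Brownian motion on the tree. Ben Arous, Cabezas and Fribergh \cite{BCF} proved that this process is the scaling limit of the walk on the trace of a branching random walk for $d>14$. It is also the limit for high-dimensional critical percolation, by work of Blanc-Renaudie and Hutchcroft \cite{BRH} and of Cabezas, Croydon and Fribergh \cite{CCF}. In these results the cycles of the graph are microscopic.

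Below dimension eight, distant branches meet. J\'arai and Nachmias \cite{JN} showed, for oriented branching random walk in low dimensions, that such meetings lower the resistance by a power. Even the existence of resistance exponents for self-intersecting random sets is a recent result \cite{BH}. One critical structure with cycles at all scales on which the walk is known to converge is planar percolation \cite{DMMY}, where the limit is described by a resistance form.

Lyons, Peres and Sun \cite{LPS} introduced the graph induced by a component of the uniform spanning forest, and proved that the component is a uniform spanning tree of that graph. Li, Liu and Peres \cite{LLP} combined this property with a cut formula to show that, for $d=5,6,7$, the return probability on the induced graph decays with exponent $4/(d-2)$. This suggests a new continuum process in these three dimensions, which crosses a region of volume $n$ in time $n^{(d-2)/4}$. We construct such a process and prove an invariance principle for the branching random walk counterpart of their graph. To our knowledge, no scaling limit was previously known for a walk of this kind in dimensions five to seven.

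\subsection{Model and main results}
Fix $d\in\{5,6,7\}$. Let $p$ be a symmetric, finitely supported, irreducible and aperiodic step distribution on $\Z^d$, with covariance matrix $\Sigma$. Let $T$ be a uniform tree on $[n]=\{1,\dots,n\}$, rooted at $1$. This is a randomly labelled Poisson$(1)$ Galton--Watson tree conditioned to have $n$ vertices. Assign positions $x=(x_i)$ with $x_1=0$ and independent increments of law $p$ along the edges. The \emph{induced graph} $H$ is the network on $[n]$ with conductances
\[
 \omega(i,j)=p(x_i-x_j)\qquad(i\ne j).
\]
A pair with $\omega(i,j)>0$ is a \emph{contact}. For example, if $p$ is uniform on $\{0,\pm e_1,\dots,\pm e_d\}$, then all contacts have the same conductance, and they join the particles at equal or neighboring sites. The walk on $H$ jumps from $i$ to $j$ at rate $\omega(i,j)$. It is reversible for the uniform probability measure $\mu_n$ on $[n]$. Put
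\[
 \varsigma=\sqrt{\det\Sigma},\qquad t_n=\varsigma\, n^{(d-2)/4},\qquad
 \hat x_i=n^{-1/4}\Sigma^{-1/2}x_i,\qquad \hat d=n^{-1/2}d_T,
\]
where $d_T$ is the tree distance. Let $Z^n_t$ be the rescaled position $\hat x$ of the walk at time $tt_n$. Write $P_n$ for the law of $Z^n$ given $H$, with the walk started from $\mu_n$.

Let $\sd$ be the tree pseudometric on $[0,1]$ coded by twice a normalized Brownian excursion. Given $\sd$, let $W$ be the continuous centered Gaussian process in $\R^d$ with $W_0=0$ and $\operatorname{Cov}(W_s-W_t)=\sd(s,t)I_d$. The pair $\cS=(\sd,W)$ is the Brownian snake, and the ISE $\mu$ is the image of Lebesgue measure under $W$. Order siblings at random, and represent the $k$th vertex in depth-first order by the $k$th interval of length $1/n$ in $[0,1]$. Then $\cS_n=(\hat d,\hat x)$ converges in law to $\cS$ for the uniform norm \cite{JM}.

\begin{theorem}[Invariance principle]\label{thm:main}
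Let $d\in\{5,6,7\}$. There is a probability measure $P$ on $C([0,\infty),\R^d)$, which is a measurable function of $\cS$ and does not depend on $p$, such that
\[
 (\cS_n,P_n)\longrightarrow(\cS,P)\quad\text{in law}.
\]
Here laws on Skorokhod space carry the weak topology. Almost surely, $P$ is the law of a stationary, reversible and ergodic Markov process $Z$ with marginal $\mu$.
\end{theorem}

The labels are exchangeable, so the annealed law of $Z^n$ started from the root converges to the annealed law of $(Z_t-Z_0)_{t\ge0}$.

The second theorem identifies the limit. For a continuous $f:\R^d\to[-\frac12,\frac12]$, define the Green form
\[
 Q_n(f)=\int_0^\infty\operatorname{Cov}_{P_n}\big(f(Z^n_0),f(Z^n_t)\big)\,dt.
\]
Let $I(ds\,dt)=\delta_0(W_s-W_t)\,ds\,dt$ be the intersection measure on $\{\sd>0\}$, constructed in Lemma~\ref{lem:intersection}. Fix a continuous nondecreasing function $\chi$ equal to zero on $[0,\frac12]$ and to one on $[1,\infty)$. For $\Lambda,\eta>0$, let $(s_a,s'_a)_{a\le k}$ be a Poisson process with intensity $\frac\Lambda2\chi(\sd/\eta)I$, and put
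\begin{equation}\label{eq:glued}
\begin{gathered}
 q_{\Lambda,\eta}(f)=\min_{z\in[-1,1]^k}\Big(-\frac12\iint\sd\,d\alpha_z\,d\alpha_z\Big),\\
 \alpha_z=(f(W_s)-\mu(f))\,ds-\sum_{a}z_a(\delta_{s_a}-\delta_{s'_a}).
\end{gathered}
\end{equation}
This is the electrical energy of the charge $f-\mu(f)$ on the continuum tree with each $s_a$ glued to $s'_a$. The variable $z_a$ is the current through the gluing. As $\eta\downarrow0$, points are added and $q_{\Lambda,\eta}(f)$ decreases to a limit $q_\Lambda(f)$.

\begin{theorem}[The limiting Green form]\label{thm:green}
The limit $Q(f)=\lim_{\Lambda\to\infty}\Lambda q_\Lambda(f)$ exists in probability and is a measurable function of $\cS$. Jointly with the convergence in Theorem~\ref{thm:main}, $Q_n(f)\to Q(f)$. The pair $(\mu,Q)$ determines $P$, and
\begin{equation}\label{eq:greenlimit}
 Q(f)=\int_0^\infty\operatorname{Cov}_P\big(f(Z_0),f(Z_t)\big)\,dt.
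\end{equation}
\end{theorem}

The proofs use both the Poisson offspring law and the induced conductances. They do not cover the spanning forest component itself, or the trace with unit conductances; see Section~\ref{sec:questions}.

\subsection{How the tree geometry enters}
Put $\kappa=(8-d)/2$, so that $\kappa\in\{\frac32,1,\frac12\}$.

\emph{The genealogy is a spanning tree.} Given the positions, $T$ is the weighted spanning tree of $H$. This is the analogue of the resampling theorem of \cite{LPS}. As in \cite{LLP}, it expresses energies through the reciprocal conductances of the cuts of $T$.

\emph{Contacts set the time scale.} Two adjacent subtrees of height $\ell$ have about $\ell^\kappa$ contacts. A macroscopic path has about $\sqrt n$ edges, each defining a cut of conductance about $n^{\kappa/2}$. Macroscopic resistances therefore have order $n^{(1-\kappa)/2}=n^{(d-6)/4}$, and multiplication by the volume gives $t_n$. For $d=5,6$ this resistance is no larger than that of a single edge, so the convergence theory for resistance forms \cite{C18} does not apply.

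\emph{Contacts are not isolated.} Counting shows that a typical contact is isolated across scales of ratio $L$ with probability at most about $L^{-\kappa}$. We improve this to $L^{-\kappa-c}$. With the extra power, we can take a union bound over contacts, including the exceptional ones that might carry most of the energy.

\subsection{Proof strategy}
We interpolate between $T$ and $H$. Let $N_\lambda$ be the multigraph obtained from $T$ by adding an independent Poisson$(\lambda\omega(i,j))$ number of edges between each pair $\{i,j\}$. For large $\lambda$, it approximates $H$ with all conductances multiplied by $\lambda$. For $\lambda$ of order $n^{-\kappa/2}$, it has a bounded number of macroscopic cycles, and its scaling limit is the glued tree in \eqref{eq:glued}. For every $\lambda$, the tree $T$ is a uniform spanning tree of $N_\lambda$. As a result, $\lambda$ times the energy of a charge is nearly a reverse martingale.

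The main task is to show that this martingale hardly moves between the two regimes. Its jump at a contact is controlled by the probability that the two endpoints are far apart in a resampled tree. An exchange of edges lowers this probability by a constant factor at each scale where the two branches have many further contacts. The improved isolation bound supplies enough such scales. This proves convergence of the Green forms, and the cut formula then gives convergence of resolvents. For tightness, we use that the loop erasure of the walk is a path of the spanning tree, and that all long tree paths have large capacity.

Resistance martingales obtained by revealing edges of a spanning tree appear in the work of Schild \cite{Schild} and of Li and Schild \cite{LS} on graph algorithms. The first-contact decomposition in Lemma~\ref{lem:small} follows Lawler's approach to random walk intersections \cite{Lawler}; for intersections of branching random walks, see \cite{AS,Baran}. Poisson gluings of the continuum tree, with another intensity, describe critical random graphs \cite{ABG}. Intersection local times of superprocesses go back to Dynkin \cite{Dynkin}.

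\subsection{Organization of the paper}
Section~\ref{sec:prelim} contains the cut formula and the basic tree estimates. Section~\ref{sec:contacts} proves the isolation bound and the exchange inequality. Section~\ref{sec:green} proves convergence of the Green forms, and Section~\ref{sec:walk} completes the proofs of both theorems. Open questions are in Section~\ref{sec:questions}.

\section{Preliminaries}\label{sec:prelim}
We express energies through cuts, and compare the conditioned tree with a model made of independent bushes.

\subsection{Notation}
Constants $c,C>0$ depend only on $d$ and $p$ unless stated otherwise. We say that $Y_{n,\delta}\to0$ in probability \emph{as $n\to\infty$ and then $\delta\to0$} if $\lim_{\delta\to0}\limsup_n\E[|Y_{n,\delta}|\wedge1]=0$. We often use the following union bound. If $E_1,\dots,E_m$ are adapted events, each with conditional probability at most $\delta$ given the past, then
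\begin{equation}\label{eq:many}
 \PP(\text{at least $\varepsilon m$ of the $E_k$ occur})\le2^m\delta^{\varepsilon m}.
\end{equation}

Let $p_m$ be the $m$-step distribution and $G=\sum_mp_m$. We use the local central limit theorem, the Gaussian tail of the maximal displacement, and the bounds
\begin{equation}\label{eq:heat}
 p_m(z)\le C(1+m)^{-d/2}e^{-c|z|^2/(1+m)},\qquad G(z)\asymp(1+|z|)^{2-d};
\end{equation}
see \cite[Chapters~2 and~4]{LL}. If $u+w\ge r$ and $v+w\ge r\ge1$, then
\begin{equation}\label{eq:three}
 \sum_zp_u(z+z_1)p_v(z+z_2)p_w(z)\le Cr^{-d/2}\big(1+(u+v)\wedge r\big)^{-d/2}.
\end{equation}
To see this, bound the two kernels with the largest indices by their maxima and sum the third.

For a finite connected network $N$, write $\omega_N(A,B)$ for the total conductance between disjoint vertex sets and $\cE_N$ for the Dirichlet energy. In a multigraph every edge has conductance one. A \emph{charge} is a signed measure $\alpha$ of total mass zero on the vertices. Its energy is
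\[
 q_N(\alpha)=\sup_u\alpha(u)^2/\cE_N(u),
\]
which is also the least energy of a flow with divergence $\alpha$. In any branching random walk we write $\omega(A,B)=\sum_{y\in A,y'\in B}p(x_y-x_{y'})$. For $f$ as in the introduction, let $\alpha_f(i)=n^{-1}(f(\hat x_i)-\mu_n(f\circ\hat x))$. Then
\[
 Q_n(f)=\frac n{t_n}q_H(\alpha_f),\qquad \frac n{t_n}=\varsigma^{-1}n^{(\kappa-1)/2}.
\]

\subsection{Cuts and spanning trees}
Give each subgraph of $N$ the product of its conductances as weight. Let $\E_N$ refer to a spanning tree $T$ chosen proportionally to its weight. For $g\in T$, let $K_g$ be the smaller component of $T-g$. Let $\nu_N$ be the measure on two-component spanning forests given by their weight divided by the total weight of spanning trees. Write $K$ for the smaller component of such a forest. Ties are broken by a fixed rule. Deleting and restoring an edge gives
\begin{equation}\label{eq:deletion}
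 \int\Phi\,d\nu_N=\E_N\sum_{g\in T}\frac{\Phi(T-g)}{\omega_N(K_g,K_g^c)}.
\end{equation}
The first part of the next lemma is the formula of \cite{KKW}, in the form used in \cite[Lemmas~2.7 and~4.2]{LLP}.

\begin{lemma}[Cut formula]\label{lem:cut}
A charge $\alpha$ has potential $\int\alpha(K)\ind_K\,d\nu_N$. Its current is the $\E_N$-mean of the unique flow on $T$ with divergence $\alpha$, and
\begin{equation}\label{eq:cut}
 q_N(\alpha)=\int\alpha(K)^2d\nu_N=\E_N\sum_{g\in T}\frac{\alpha(K_g)^2}{\omega_N(K_g,K_g^c)}.
\end{equation}
Moreover, every real function $b$ on two-component forests satisfies
\begin{equation}\label{eq:contraction}
 \cE_N\Big(\int b\,\ind_K\,d\nu_N\Big)\le\int b^2d\nu_N.
\end{equation}
\end{lemma}
\begin{proof}
The flow on $T$ carries $\alpha(K_g)$ out of $K_g$ along $g$. Its mean on an edge $(i,j)$ is the conductance of that edge times $\int\alpha(K)(\ind_K(i)-\ind_K(j))\,d\nu_N$. This is a gradient flow with divergence $\alpha$, so it is the current. Integrating the potential against $\alpha$ gives \eqref{eq:cut}. For \eqref{eq:contraction}, let $u=\int b\ind_K\,d\nu_N$ and let $\alpha$ be the charge with potential $u$. Then $\cE_N(u)=\int b\,\alpha(K)\,d\nu_N$, and also $\cE_N(u)=\int\alpha(K)^2d\nu_N$. Apply Cauchy--Schwarz.
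\end{proof}

\begin{lemma}[Resampling]\label{lem:resampling}
Given $x$, the tree $T$ is the weighted spanning tree of $H$. Given $x$ and $N_\lambda$, with parallel edges labelled in random order, $T$ is a uniform spanning tree of $N_\lambda$.
\end{lemma}
\begin{proof}
By symmetry of $p$, the pair $(T,x)$ has probability $n^{2-n}\prod_{e\in T}\omega(e)$. Given $x$, the probability of $T$ together with multiplicities $k(e)$ is proportional to
\[
 \prod_{e\in T}\omega(e)\prod_e\frac{(\lambda\omega(e))^{k(e)-\ind_T(e)}}{(k(e)-\ind_T(e))!}.
\]
As a function of $T$, this is proportional to $\prod_{e\in T}k(e)$.
\end{proof}

From now on we write $A_g=\omega(K_g,K_g^c)$ and $m_g=|K_g|/n$. Note that $|\alpha_f(K_g)|\le m_g$.

\subsection{Poisson trees and arms}
A \emph{bush} is an unconditioned Poisson$(1)$ branching random walk. The first three facts below are classical consequences of Cayley's and Otter's formulas and Kolmogorov's estimate; see \cite[Chapter~6]{Pitman}.
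\begin{enumerate}[label=(T\arabic*),leftmargin=*]
\item A bush has height at least $h$ with probability $\asymp1/h$, and size at least $s$ with probability $\asymp s^{-1/2}$. The total size of $k$ bushes is $s$ with probability $\frac ks e^{-s}s^{s-k}/(s-k)!\le C(ks^{-3/2}\wedge k^{-2})$.
\item A given tree on $m$ of the labels is contained in $T$ with probability $mn^{1-m}$. Hence an abstract tree with $m$ vertices has on average at most $Cnme^{-m^2/2n}$ embeddings in $T$.
\item On average, at most $Cnk^{-3/2}$ edges of $T$ have $|K_g|=k$. Seen from such an edge, the two sides are independent uniform rooted trees.
\item The largest generation of a uniform rooted tree with $k$ vertices exceeds $y$ with probability at most $Ce^{-cy^2/k}$ \cite[Theorem~1.1]{ADJ}.
\end{enumerate}

An \emph{arm} consists of a spine $v_0,v_1,\dots$, whose positions $S_s$ form a $p$-walk, and an independent bush $\cB_s$ rooted at each $v_s$. The \emph{height} of a vertex is its distance from the spine. Under $\bP^z$ we take two independent arms, marked $+$ and $-$, with $S_0^+=0$ and $S_0^-=z$. Put $\bP=\sum_zp(z)\bP^z$, with expectation $\bE$. The \emph{offset} at time $s$ is $D_s=S_s^--S_s^+$.

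A path $i=v_0,\dots,v_D=j$ in $T$ also has bushes, namely the components left by deleting its edges. We read them from $i$ as the $+$ arm and from $j$ as the $-$ arm.

\begin{lemma}[Removing the conditioning]\label{lem:uncondition}
Let $D\ge8$. Let $F\ge0$ be a translation-invariant function of the two arms up to times $D_+$ and $D_-$, where $D_++D_-\le3D/4$. Then
\begin{equation}\label{eq:uncondition}
 \E\sum_{i,j:\,d_T(i,j)=D}\omega(i,j)F\le Cn^{5/2}D^{-2-d/2}\,\bE F.
\end{equation}
If $F$ is instead such a function of at most $D/2$ consecutive bushes, and $i,j$ are uniform vertices, then $\E[F;d_T(i,j)=D]\le C\sqrt nD^{-2}\,\bE F$.
\end{lemma}
\begin{proof}
Given $d_T(i,j)=D$, the $D+1$ bushes are independent bushes conditioned to have total size $n$. By (T1), (T2) and Stirling's formula, $\PP(d_T(i,j)=D)$ is at most $C\sqrt n$ times the probability of this conditioning event. At least $D/8$ bushes do not enter $F$, and they have any prescribed total size with probability at most $CD^{-2}$. This proves the second claim. For the first, regard $\omega(i,j)$ as the law of the initial offset. At least $D/4$ steps of the path do not enter $F$, and they have the required sum with probability at most $CD^{-d/2}$.
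\end{proof}

For $\rho\in(0,\infty]$, let $A_g(\rho)$ be the contribution to $A_g$ of the pairs whose two positions lie within $\rho n^{1/4}$ of both endpoints of $g$.

\begin{lemma}[Mean cut conductance]\label{lem:meancut}
If $\rho n^{1/4}\ge1$, then $\E\sum_{g\in T}m_gA_g(\rho)\le C(1\wedge\sqrt\rho)\,n^{(1+\kappa)/2}$.
\end{lemma}
\begin{proof}
Consider the pairs at distances $a\le b$ from $g$ on its two sides. By (T2) and (T3), their expected number, summed over $g$ with weight $m_g$, is at most $C\sqrt n(1+a)(1+b)e^{-b^2/2n}$. The first particle meets the distance constraint with probability at most $1\wedge C(\rho^2\sqrt n/(1+a))^{1/4}$. Given its position, the pair has mean conductance at most $C(1+b)^{-d/2}$. Sum over $a\le b$, using $\kappa>1/4$.
\end{proof}

For an arm, put $O_r(z)=r^{-2}\sum_y(1+|x_y-z|/\sqrt r)^{-9/2}$, where the sum is over all its vertices.

\begin{lemma}[Occupation at many scales]\label{lem:occupation}
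Let $r_1\ge1$ and $r_{k+1}\ge2r_k$. For an arm started within one step of the origin,
\[
 \bE\exp\Big(\sum_{k\le m}\max_{s\le r_k}\frac{|S_s|}{\sqrt{r_k}}\Big)\le C^m,\qquad
 \bE\exp\Big(c\sum_{k\le m}O_{r_k}(0)\Big)\le C(r_m/r_1)^{1/4}.
\]
\end{lemma}
\begin{proof}
Split the walk at the times $r_k$. The first sum is then at most a constant times a sum of $m$ independent variables with uniformly Gaussian tails.

For the second bound, put $\rho=\sqrt{r_1}$, $\rho'=\sqrt{r_m}$ and
\[
 V(z)=(\rho+|z|)^{-2}(1+|z|/\rho')^{-1/2},\qquad w(z)=(\rho+|z|)^{-2}V(z).
\]
Then $\sum_kO_{r_k}(0)\le C\sum_yw(x_y)$ and $V^2\le w$. Since $d>9/2$, \eqref{eq:heat} gives $G*w\le CV$. Let $u_h(z)$ be the mean of $\exp(\varepsilon\sum w(x_y))$ over generations $0,\dots,h$ of a bush at $z$. Thus $u_{-1}=1$ and $u_h=\exp(\varepsilon w+p*u_{h-1}-1)$. For small $\varepsilon$, the function $\psi=2\varepsilon G*w$ satisfies $\psi^2/2\le\varepsilon w$, and hence
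\[
 \exp(\varepsilon w+p*\psi)=\exp(\psi-\varepsilon w)\le1+\psi.
\]
By induction, $u_h\le1+\psi\le1+C\varepsilon V$ for all $h$.

It remains to bound $\bE\prod_s(1+C\varepsilon V(S_s))$. Put $\varphi(z)=(\rho+|z|)^{-5/2}$ and $U=1+\sqrt{\rho'}\,G*\varphi$. Since $G*\varphi(z)\asymp(\rho+|z|)^{-1/2}$, we have $p*U=U-\sqrt{\rho'}\varphi\le(1-cV)U$. For small $\varepsilon$ this gives $(1+C\varepsilon V)\,p*U\le U$. As $U\ge1$, the mean of the product is at most $\sup U\le C\sqrt{\rho'/\rho}$.
\end{proof}

We also use three consequences of $\cS_n\to\cS$.
\begin{enumerate}[label=(S\arabic*),leftmargin=*]
\item The largest spatial diameter and the largest $\mu_n$-mass of a $\hat d$-ball of radius $\eta$ tend to zero in probability as $n\to\infty$ and then $\eta\to0$.
\item For fixed $\eta$, the reciprocal of the smallest mass of such a ball is tight.
\item For fixed $\eta$, the mass of the $i$ for which some $j$ has $\hat d(i,j)\ge\eta$ and $|\hat x_i-\hat x_j|\le\rho$ tends to zero in probability as $n\to\infty$ and then $\rho\to0$.
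\end{enumerate}
The first two hold because $W$ is continuous on the continuum tree, whose mass measure is nonatomic and has full support. For (S3), by compactness it suffices to show that for fixed $s$, almost surely no $t$ has $\sd(s,t)\ge\eta$ and $W_t=W_s$. The process $W$ is H\"older of every order below $1/4$. So for all small $\delta$, such a $t$ would give $t'\in\delta\Z$ with $\sd(s,t')\ge\eta/2$ and $|W_{t'}-W_s|\le\delta^{2/9}$. This has probability $O_\eta(\delta^{2d/9-1})$, which tends to zero.

\section{Repeated contacts}\label{sec:contacts}
We show that the two arms at a contact meet again at a positive fraction of scales. The exponent in the probability of failure must be strictly larger than $\kappa$.

\subsection{The isolation bound}
Let $U^\pm(a;\ell)$ be the set of vertices of height at most $\ell$ in the bushes $\cB^\pm_s$ with $a\le s\le a+\ell$. Put
\[
 X(a;\ell)=\omega\big(U^+(a;\ell),U^-(a;\ell)\big),\qquad X(\ell)=X(0;\ell).
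\]
Given $D_a=z$, the variable $X(a;\ell)$ has the law of $X(\ell)$ under $\bP^z$.

\begin{lemma}[Small contact counts]\label{lem:small}
There is $c_0\in(0,1]$ such that $\bP(X(\ell)\le\xi\ell^\kappa)\le C\xi^{1+c_0}$ for all $\ell\ge1$ and $\xi>0$.
\end{lemma}
\begin{proof}
The two initial vertices form a contact, so we may assume that $\xi$ is small and $\xi\ell^\kappa\ge c$. Put $t=1/(\xi\ell^\kappa)$. It suffices to bound $\bE e^{-tX(\ell)}$. Half of the $+$ arm will give the exponent one, and the other half gives the gain.

\emph{The first contact.} Take independent bushes $\cB,\cB'$ at $0$ and $z$, both stopped at generation $\ell$. Order siblings in $\cB$ by independent uniform labels, and let $\preceq$ be the depth-first order. With $\psi(y)=\omega(y,\cB')$, comparison with $\int_0^\infty e^{-ts}ds$ gives
\[
 \sum_{y\in\cB}\psi(y)\exp\Big(-t\sum_{y''\preceq y}\psi(y'')\Big)\le1/t.
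\]
In the outer sum keep only the contacts $(y,y')$ whose generations $h,h'$ are both at least $\ell/2$. Such contacts require both bushes to reach generation $\ell/2$, which has probability at most $C\ell^{-2}$. Fix $\varepsilon>0$, take expectations, and sum over $|z|\le\xi^{-\varepsilon}\sqrt\ell$. The result is at most $Ct^{-1}\xi^{-d\varepsilon}\ell^{d/2-2}$.

Now evaluate this sum from the point of view of $(y,y')$. For fixed $h,h'$, the two reversed ancestral lines and the bushes attached to them form a truncation of the two arms under $\bP$, with $z=S^-_{h'}-S^+_h$. The vertices $y''\preceq y$ lie on the $+$ spine or in the subtrees to its left. Let $X^{\rm left}$ be the part of $X(\ell)$ coming from the $+$ spine and these left subtrees. There are at least $c\ell^2$ choices of $h,h'$, and the restriction on $z$ fails with probability at most $C\exp(-c\xi^{-2\varepsilon})$. Since $d/2-4=-\kappa$, we obtain
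\begin{equation}\label{eq:left}
 \bE e^{-tX^{\rm left}}\le C_\varepsilon\xi^{1-d\varepsilon}.
\end{equation}

Let $\cK$ be generated by the $+$ spine and the whole $-$ arm. Given $\cK$, the subtrees hanging from the $+$ spine form a Poisson process. Let $h_s$ be the conditional mean of $1-e^{-tY}$, where $Y$ is the contribution to $X(\ell)$ of one subtree hanging from $v_s^+$. Put $\mathfrak h=\sum_{s\le\ell}h_s$. The subtrees at $v_s^+$ contribute the factor $e^{-h_s}$ to the conditional Laplace transform. Those on the left contribute at least $\int_0^1e^{-uh_s}du\ge e^{-h_s/2}$. Therefore
\begin{equation}\label{eq:half}
 \bE[e^{-tX(\ell)}\mid\cK]\le e^{-\mathfrak h/2}\,\bE[e^{-tX^{\rm left}}\mid\cK].
\end{equation}
It remains to prove
\begin{equation}\label{eq:hlarge}
 \bP\big(\mathfrak h<c\log(1/\xi)\big)\le C\xi^2.
\end{equation}
The lemma then follows from \eqref{eq:left} and \eqref{eq:half} with $d\varepsilon<c/2$.

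\emph{One scale.} For $2r\le\ell$, consider the bushes with $r\le s<2r$. Let $V^+$ be their $+$ vertices with height in $[r,2r]$, and let $V^-$ be their $-$ vertices with height at most $r$. Put
\[
 X_r=\omega(V^+,V^-),\qquad\mathfrak h_r=-\log\bE[e^{-tX_r}\mid\cK]\le\sum_{r\le s<2r}h_s.
\]
Condition on the two spines up to time $r$ and on the $-$ bushes before time $r$. In either set $V^\pm$, the mean number of pairs at distance $\sigma$ is at most $Cr^2(1+\sigma)$. Apply \eqref{eq:three} to two contacts, with $w$ the number of steps shared by their paths. This bounds the conditional mean of $X_r^2$ by
\[
 Cr^{-d/2}\sum_{\sigma\le Cr}r^4(1+\sigma)^{3-d/2}\le Cr^{2\kappa}.
\]
Suppose that $|S_r^\pm|\le B\sqrt r$, and fix $\delta>0$. There are $b,B'>0$, depending on $B$ and $\delta$, such that the following hold with conditional probability at least $1-\delta$. The $+$ spine stays in the ball of radius $B'\sqrt r$ during $[r,2r]$. At least $br^2$ vertices of $V^-$ lie in this ball. Finally, $\bE[X_r^2\mid\cK]\le B'r^{2\kappa}$. For the second assertion, (T1) shows that with high probability one of the $r$ bushes has size at least $2br^2$ and height at most $r$, when $b$ is small. Markov's inequality then controls the number of vertices outside the ball.

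For $r$ above a constant $r_*(B,\delta)$, the local central limit theorem gives $\bE[X_r\mid\cK]\ge b'r^\kappa$ on this event. If also $tr^\kappa\ge1$, the Paley--Zygmund inequality gives $\mathfrak h_r\ge b''$. Here $b',b''>0$ depend only on $B$ and $\delta$.

\emph{Many scales.} Use $r_k=4^k\lceil r_*\vee t^{-1/\kappa}\rceil$ for $1\le k\le m$, with $m$ maximal subject to $2r_m\le\ell$. Then $m\ge\frac13\log(1/\xi)-C_{B,\delta}$. By Lemma~\ref{lem:occupation}, for large $B$ the bound on $|S^\pm_{r_k}|$ fails at $m/4$ or more scales with probability at most $Ce^{-6m}$. By \eqref{eq:many}, for small $\delta$ the probability that $\mathfrak h_{r_k}<b''$ at $m/4$ or more of the other scales is at most $e^{-6m}$. Outside these events $\mathfrak h\ge b''m/2$, which proves \eqref{eq:hlarge}.
\end{proof}

The first consequence is uniform integrability in the cut formula. Put $w_g=(n/t_n)m_g^2/A_g$.

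\begin{corollary}[Reciprocal cut conductances]\label{cor:cuts}
Join the roots of two independent uniform rooted trees of sizes at least $k$ by a $p$-step, and let $A$ be the conductance between the trees. Then
\begin{equation}\label{eq:reciprocal}
 \E[A^{-1};A\le\xi k^{\kappa/2}]\le C(1\wedge\xi)^ck^{-\kappa/2}.
\end{equation}
The same holds if one tree is replaced by the bushes $s\le\sqrt k$ of an arm. Moreover, the variables $\sum_{g\in T}w_g$ are uniformly integrable in $n$, and
\begin{equation}\label{eq:UI}
 \E\sum_{g\in T}w_g\ind_{\{m_g\le\delta\text{ or }A_g\le\delta n^{\kappa/2}\}}\le C\delta^c.
\end{equation}
\end{corollary}
\begin{proof}
Let $\xi$ be small and $h=\lfloor\xi^\varepsilon\sqrt k\rfloor$. If $h=0$, the event $A\le\xi k^{\kappa/2}$ is empty. Otherwise, by (T4), the first $2h$ generations of each tree contain at most half of its vertices, except with probability $C\exp(-c\xi^{-2\varepsilon})$. On that event, (T1) bounds the law of these generations by a constant times the size-biased law, which is their law in an arm. They determine $X(h)$, and $A\ge X(h)$. For small $\varepsilon$, Lemma~\ref{lem:small} gives $\PP(A\le\xi k^{\kappa/2})\le C\xi^{1+c}$, and \eqref{eq:reciprocal} follows.

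By (T3), the edges with $|K_g|=k$ contribute at most $Cn^{-1}(k/n)^{(1-\kappa)/2}$ to $\E\sum w_g$. The restriction $A_g\le\delta n^{\kappa/2}$ gives the additional factor $(\delta(n/k)^{\kappa/2})^c$, where $c$ may be taken small. Summing over $k$ proves \eqref{eq:UI}. The terms not counted in \eqref{eq:UI} sum to at most $C\delta^{-1}n^{-1/2}\sum_gm_g\le C\delta^{-1}\iint\hat d\,d\mu_n\,d\mu_n$, which is bounded in $L^2$ by (T2). This proves uniform integrability.
\end{proof}

To iterate the isolation bound, we need a version for arms that start apart.

\begin{lemma}[Separated starting points]\label{lem:offset}
There are $c_1\in(0,1]$ and $a_*$ such that, for $\ell\ge a\ge a_*$,
\[
 a^{-d/2}\sum_{|z|\le\sqrt a}\bP^z\big(X(\ell)\le a^\kappa\big)\le C(a/\ell)^{\kappa+c_1}.
\]
\end{lemma}
\begin{proof}
For a fixed threshold $y$, put $\pi(a,\ell)=a^{-d/2}\sum_{|z|\le\sqrt a}\bP^z(X(\ell)\le y)$. We first prove that, for $y\le a^\kappa$ and integer $\Theta\ge2$,
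\begin{equation}\label{eq:recursion}
 \pi(a,\ell)\le C\big(\Theta^{d+9}(a/\ell)^\kappa\big)^{1+c_0}+C\Theta^{-8}\pi(\Theta^2a,\ell-a)+Ce^{-c\Theta}.
\end{equation}

\emph{Adding initial segments.} The local central limit theorem gives $\pi(a,\ell)\le C\bP(X(a;\ell)\le y)$. Call a vertex \emph{low} if it has height at most $a$ in a bush with $s<a$. Let $\Xi$ be the conductance between the low vertices of each arm and the whole of the other arm. With probability at least $c$, independently of $X(a;\ell)$, all bushes with $s<a$ have height at most $a$. In that case $X(\ell)\le X(a;\ell)+\Xi$. Since $X(2a;\ell-a)\le X(a;\ell)$, for $B=\Theta^{d+9}$ we get
\begin{equation}\label{eq:twoterms}
 c\,\pi(a,\ell)\le\bP\big(X(\ell)\le2Ba^\kappa\big)+\bP\big(X(2a;\ell-a)\le y,\ \Xi>Ba^\kappa\big).
\end{equation}
Lemma~\ref{lem:small} bounds the first term.

\emph{The additional contacts.} Let $\mathcal H$ be generated by the two arms from time $2a$ on, each translated to start at the origin. Let $O$ be the sum of their two variables $O_a(0)$. We claim that
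\begin{equation}\label{eq:extra}
 \bE[\Xi\,\ind_{\{D_{2a}=z\}}\mid\mathcal H]\le Ca^{-d/2}a^\kappa(1+O).
\end{equation}
A contact between a low $+$ vertex and the $-$ arm does not involve the $+$ increments in $(a,2a]$. These increments produce $D_{2a}=z$ with probability at most $Ca^{-d/2}$. The contacts with the $-$ bushes before time $2a$ have mean conductance at most
\[
 \sum_{s,h\le a}\ \sum_{s'<2a,\,h'\ge0}p_{s+h+s'+h'+1}(0)\le Ca^\kappa.
\]
There are on average at most $Ca^2$ low $+$ vertices, each separated from $v^-_{2a}$ by between $2a$ and $5a$ steps. By \eqref{eq:heat}, their contacts with the later $-$ bushes have conditional mean at most $Ca^\kappa O$. The other arm is symmetric, and \eqref{eq:extra} follows.

The variable $X(2a;\ell-a)$ is determined by $\mathcal H$ and $D_{2a}$. By Lemma~\ref{lem:occupation}, we have $O\le\Theta$ and $|D_{2a}|\le\Theta\sqrt a$ except with probability $Ce^{-c\Theta}$. Markov's inequality and \eqref{eq:extra} therefore bound the last term of \eqref{eq:twoterms} by $Ce^{-c\Theta}+CB^{-1}\Theta^{d+1}\pi(\Theta^2a,\ell-a)$. This proves \eqref{eq:recursion}.

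\emph{Iteration.} We may assume that $\ell/a$ is large. Take $y=a^\kappa$ and $\Theta=\lceil(\ell/a)^\varepsilon\rceil$, so that $C\Theta^{-8}\le\Theta^{-7}$. Iterate \eqref{eq:recursion} until the first argument exceeds $\ell/4$, and then use $\pi\le C$. The second argument stays above $\ell/2$. At step $j$ the first term has grown by a factor of at most $C\Theta^{6j}$, since $\kappa(1+c_0)\le3$. Hence
\[
 \pi(a,\ell)\le C\Theta^{2d+18}(a/\ell)^{\kappa(1+c_0)}+C(a/\ell)^{7/2}+Ce^{-c\Theta}.
\]
Choose $\varepsilon$ small.
\end{proof}

\subsection{Good scales and edge exchange}
Fix $\lambda>0$, $\Gamma\ge1$, an even integer $a_1\ge2$ and a multiple $L$ of $100$. Put $a_k=a_1L^{k-1}$ and $\ell_k=a_{k+1}/100$. Let $T$ be a spanning tree of a multigraph $N$, and let $i=v_0,\dots,v_D=j$ be a path in $T$. Write $U_k^\pm=U^\pm(a_k;\ell_k)$. For $2\ell_k\le t<3\ell_k$, let $K(t)$ be the component of $i$ after deleting the edge $v_tv_{t+1}$. With $T$ rooted at $i$, let $J_k(t)$ be the set of descendants of $v_{a_k}$ in $K(t)$, including $v_{a_k}$, that lie within distance $3\ell_k$ of $i$. Scale $k$ is \emph{good} for $(i,j)$ if $D\ge10\ell_k$ and
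\begin{enumerate}[label=(G\arabic*),leftmargin=*]
\item $\omega_N(U_k^+,U_k^-)\ge\lambda a_k^\kappa/2$;
\item $\omega_N(J_k(t),K(t)^c)\le\Gamma\lambda a_k^\kappa$ for at least half of the $t\in[2\ell_k,3\ell_k)$.
\end{enumerate}
Let $M(i,j)$ be the number of good scales. At a good scale there are many ways to shorten the path, and not many more ways to undo the change. The resulting bound holds in every multigraph.

\begin{lemma}[Exchange inequality]\label{lem:exchange}
If $T$ is a uniform spanning tree of a finite connected multigraph $N$, then for all vertices $i,j$ and integers $r\ge0$,
\[
 \PP_N(M(i,j)\ge r)\le\Big(\frac{16\Gamma}{16\Gamma+1}\Big)^r.
\]
\end{lemma}
\begin{proof}
Suppose that $M\ge r+1$, and let $k$ be the $(r+1)$th good scale. Delete an edge $g=v_tv_{t+1}$ with $t$ as in (G2), and add an edge $e$ of $N$ between $U_k^+$ and $U_k^-$. The result is a spanning tree $T'$. Send mass $(\ell_k\lambda a_k^\kappa)^{-1}$ from $T$ to $T'$ for each such move. By (G1) and (G2), the tree $T$ sends mass at least $1/4$.

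The path from $i$ to $j$ in $T'$ has length in $[2a_k,6\ell_k+1]$. These intervals are disjoint, so $T'$ determines $k$. They also show that no scale $k'\ge k$ is good in $T'$. The first $a_k$ bushes from either end are unchanged. As $3\ell_{k-1}<a_k$ and $10\ell_{k-1}<2a_k$, every lower scale keeps its status. Thus $M=r$ in $T'$.

Given $T'$, the edge $e$ is one of the first $3\ell_k+1$ edges of its path. The pair $(T',e)$ determines $K(t)$ and $J_k(t)$, and $g$ joins $J_k(t)$ to $K(t)^c$. By (G2), the tree $T'$ receives mass at most $4\Gamma$. Hence $\PP_N(M\ge r+1)\le16\Gamma\,\PP_N(M=r)$, which gives the claim.
\end{proof}

Under the annealed law, on the other hand, contacts between distant vertices have many good scales.

\begin{proposition}[Many good scales]\label{prop:good}
There are $L,\Gamma$ and $\varepsilon,c_2>0$ with the following property. If $a_1\ge\Gamma$, $\lambda a_1^\kappa\ge\Gamma$, $m\ge1$ and $D\ge a_1L^m$, then for the tree $T$ in $N_\lambda$,
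\[
 \E\sum_{i,j:\,d_T(i,j)=D}\omega(i,j)\ind_{\{M(i,j)<\varepsilon m\}}\le Cn^{5/2}D^{-2-d/2}L^{-(\kappa+c_2)m}.
\]
\end{proposition}
\begin{proof}
Take $c_2=c_1/4$, and choose $\varepsilon$ with $(\kappa+c_1/2)(1-11\varepsilon)\ge\kappa+c_1/3$. Call an event negligible if its probability is at most $CL^{-(\kappa+c_2)m}$. We consider only scales $k\le m$. Lemma~\ref{lem:uncondition} will be applied separately to each exceptional event, so we may estimate these events under $\bP$.

\emph{Contacts between the arms.} Put $\Theta=\lceil L^{\varepsilon'}\rceil$. Condition on the arms up to time $a_k/2$, and suppose that $|D_{a_k/2}|\le\Theta\sqrt{a_k}$. By \eqref{eq:heat} and Lemma~\ref{lem:offset} with $a=4\Theta^2a_k$, the conditional probability of $X(a_k;\ell_k)\le a_k^\kappa$ is at most
\[
 Ce^{-c\Theta^2}+C\Theta^d(\Theta^2/L)^{\kappa+c_1}\le L^{-\kappa-c_1/2},
\]
if $\varepsilon'$ is small and $L$ is large. By Lemma~\ref{lem:occupation}, the offset condition fails at $\varepsilon m$ or more scales with probability at most $C^me^{-c\varepsilon\Theta m}$. Now apply \eqref{eq:many}. For large $L$, outside a negligible event,
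\begin{equation}\label{eq:tenscales}
 \omega(U_k^+,U_k^-)>a_k^\kappa\quad\text{for at least $10\varepsilon m$ scales.}
\end{equation}
Fix such an $L$. The remaining constants may depend on it.

\emph{Contacts across the cuts.} Let $V_k$ be the set of vertices of height at most $3\ell_k$ in the bushes $a_k\le s<3\ell_k$. It contains every $J_k(t)$. The average over $t$ of $\omega(J_k(t),K(t)^c)$ is at most $\Xi_k^0+\Xi_k^++\Xi_k^-$, defined as follows. The term $\Xi_k^0$ is the part of this average whose second endpoint lies in a bush with $t<s'\le4\ell_k$. The terms $\Xi_k^+$ and $\Xi_k^-$ are the conductances from $V_k$ to the bushes with $4\ell_k<s'\le D/2$ and with $s'>D/2$, respectively. Lemma~\ref{lem:uncondition} applies to each of these three families. Under $\bP$, we enlarge the last two by using the infinite arms.

The variables $\Xi_k^0$ are independent. They have mean at most $C\ell_k^\kappa$, by the sum following \eqref{eq:extra}. For $\Xi_k^+$, condition on the $+$ increments and bushes after time $4\ell_k$. This is a filtration in decreasing $k$. Each vertex of $V_k$ is between $\ell_k$ and $7\ell_k$ independent steps from $v^+_{4\ell_k}$, so \eqref{eq:heat} bounds the conditional mean by $C\ell_k^\kappa O^+_{\ell_k}(S^+_{4\ell_k})$. For $\Xi_k^-$, condition on the $-$ arm and on the $+$ arm up to time $a_k/2$. This is a filtration in increasing $k$, and in the same way the conditional mean is at most $C\ell_k^\kappa O^-_{\ell_k}(S^+_{a_k/2})$. Here $O^\pm$ refers to the $\pm$ arm.

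We have $O_r(z)\le(1+|z|/\sqrt r)^{9/2}O_r(0)$. By Lemma~\ref{lem:occupation}, there is $B_1$ such that, outside a negligible event, each of the two conditional means exceeds $B_1a_k^\kappa$ at no more than $2\varepsilon m$ scales. Markov's inequality and \eqref{eq:many}, applied to each of the three families, now give a constant $B$ such that, outside negligible events,
\begin{equation}\label{eq:sevenscales}
 \Xi_k^0+\Xi_k^++\Xi_k^-\le Ba_k^\kappa\quad\text{for all but $7\varepsilon m$ scales.}
\end{equation}

\emph{The added edges.} Condition on $(T,x)$. At a scale satisfying the inequalities in \eqref{eq:tenscales} and \eqref{eq:sevenscales}, (G1) fails with probability at most $e^{-c\Gamma}$. By Markov's inequality, (G2) fails with probability at most $2(1+B)/\Gamma$. For each condition, different scales use disjoint sets of pairs and are independent. For large $\Gamma$, each condition therefore fails at $\varepsilon m$ or more of these scales with negligible conditional probability; we integrate this using \eqref{eq:uncondition} with $F=1$. At least $\varepsilon m$ good scales remain.
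\end{proof}

\section{Convergence of the Green forms}\label{sec:green}
We replace $H$ by a sparse multigraph, discard its short cycles, and pass to the limit. Fix a continuous $f$ with $|f|\le1/2$, write $\alpha=\alpha_f$, and put
\[
 \Lambda=\varsigma^{-1}\lambda n^{\kappa/2},\qquad
 Y_\lambda=\frac{n}{t_n}\lambda\,q_{N_\lambda}(\alpha)=\frac\Lambda{\sqrt n}\,q_{N_\lambda}(\alpha).
\]
When we say that $\Lambda$ is fixed, $\lambda$ depends on $n$ through this relation.

\subsection{Thinning the contacts}
\begin{proposition}[Stability under thinning]\label{prop:thinning}
$Y_\lambda-Q_n(f)\to0$ in probability as $n\to\infty$ and then $\Lambda\to\infty$.
\end{proposition}
\begin{proof}
We will prove that, for large $n$, large $\Lambda$ and $\lambda\le\log^2n$,
\begin{equation}\label{eq:derivative}
 -\lambda\frac d{d\lambda}\E e^{-Y_\lambda}\le C\Lambda^{-c}.
\end{equation}
Fix a small $b\in(0,1/18]$, and write $N=N_\lambda$.

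\emph{Thin cuts.} Given $(T,x)$, the cut at $g$ contains $1+\text{Poisson}(\lambda A_g)$ edges of $N$. Lemmas~\ref{lem:cut} and~\ref{lem:resampling} give
\begin{equation}\label{eq:super}
 \E[Y_\lambda\mid x]=\frac n{t_n}\E\Big[\sum_g\frac{\alpha(K_g)^2}{A_g}(1-e^{-\lambda A_g})\Bigm|x\Big]\le Q_n(f).
\end{equation}
In particular $\E Y_\lambda\le\E Q_n(f)\le C$, by Corollary~\ref{cor:cuts}. Call a two-component forest of $N$ \emph{thin} if $\omega_N(K,K^c)\le\Lambda^{1-b}$. Let $Y^{\rm thin}$ be the contribution of thin forests to $Y_\lambda$ in \eqref{eq:cut}. The same computation gives
\begin{equation}\label{eq:thin}
 \E Y^{\rm thin}\le\E\sum_gw_g\,\PP\big(\text{Poisson}(\lambda A_g)\le\Lambda^{1-b}\bigm|A_g\big)\le C\Lambda^{-cb}.
\end{equation}
Here we used \eqref{eq:UI} when $\lambda A_g\le2\Lambda^{1-b}$, and the Poisson lower tail otherwise.

\emph{The derivative.} For an edge $e$ of $N$, let $R_e$ be its effective resistance and $\theta(e)$ the current of $\alpha$ through it. By Kirchhoff's formula, $e$ is an added edge with conditional probability $1-R_e$. The Mecke formula thus reads
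\begin{equation}\label{eq:mecke}
 \lambda\,\E\sum_{e=\{i,j\}}\omega(e)F(N,e)=\E\sum_{e\in N}(1-R_e)F(N-e,e).
\end{equation}
Here and below, sums over $e\in N$ omit bridges. Deleting $e$ increases $Y_\lambda$ by
\[
 \Delta_e=\frac\Lambda{\sqrt n}\,\frac{\theta(e)^2}{1-R_e}.
\]
Hence $Y_\lambda-\sum_e(1-R_e)\Delta_e$ is the rescaled energy on the bridges, which is at most $Y^{\rm thin}$. Differentiate in both the Poisson intensity and the prefactor $\lambda$, and use \eqref{eq:mecke}:
\begin{align}
 -\lambda\frac d{d\lambda}\E e^{-Y_\lambda}
 &=\E\Big[e^{-Y_\lambda}\Big(Y_\lambda-\sum_{e\in N}(1-R_e)(1-e^{-\Delta_e})\Big)\Big]\notag\\
 &\le\E Y^{\rm thin}+\E\sum_{e\in N}(1-R_e)(\Delta_e\wedge\Delta_e^2).\label{eq:jumps}
\end{align}
Split the potential $\int\alpha(K)\ind_Kd\nu_N$ into the integrals over forests that are not thin and over thin forests. Let $\theta',\theta''$ be their gradients, and define $\Delta'_e,\Delta''_e$ from them as above. By \eqref{eq:contraction},
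\[
 \sum_e(1-R_e)\Delta'_e\le Y_\lambda,\qquad\sum_e(1-R_e)\Delta''_e\le Y^{\rm thin}.
\]
Also $\Delta_e\wedge\Delta_e^2\le16(\Delta'_e\wedge\Delta_e'^2)+4\Delta''_e$. It therefore suffices to bound the last sum in \eqref{eq:jumps} with $\Delta'$ in place of $\Delta$.

\emph{The size of a jump.} Let $e=\{i,j\}$. Only forests separating $i$ from $j$ contribute to $\theta'(e)$, and their total $\nu_N$-mass is $R_e\le1$. They are forests of $N-e$, and on them $\nu_N=(1-R_e)\nu_{N-e}$. Since $|\alpha(K)|\le1$, equation \eqref{eq:deletion} in $N-e$ gives
\begin{equation}\label{eq:jumpsize}
 \Delta'_e\le\frac\Lambda{\sqrt n}\,\nu_{N-e}(\text{separates $i,j$ and is not thin})\le2\Lambda^b\,\E_{N-e}[\hat d(i,j)].
\end{equation}

Take $L,\Gamma,\varepsilon$ from Proposition~\ref{prop:good}. Let $a_1$ be the least even integer allowed there, and let $m$ be maximal with $a_1L^m\le\Lambda^{-2b}\sqrt n$. Since $\sqrt n\asymp(\Lambda/\lambda)^{1/\kappa}$ and $\lambda\le\log^2n$, we have $L^m\ge c\Lambda^{1/\kappa-3b}\ge c\sqrt\Lambda$. Lemma~\ref{lem:exchange} gives
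\[
 \PP_{N-e}(M(i,j)\ge\varepsilon m)\le C\Lambda^{-c_3},
\]
with $c_3>0$ independent of $b$. Assume $4b\le c_3$. Call $(i,j)$ \emph{bad} if $\hat d(i,j)>\Lambda^b$, or if $\hat d(i,j)>\Lambda^{-2b}$ and $M(i,j)<\varepsilon m$. Then
\[
 \hat d\le\Lambda^{-2b}+\Lambda^b\ind_{\{M\ge\varepsilon m\}}+\hat d\,\ind_{\rm bad}.
\]
For large $\Lambda$, \eqref{eq:jumpsize} now gives $\Delta'_e\le4\Lambda^{-b}+2\Lambda^b\E_{N-e}[\hat d\,\ind_{\rm bad}]$, and therefore
\[
 \Delta'_e\wedge\Delta_e'^2\le8\Lambda^{-b}\Delta'_e+4\Lambda^b\,\E_{N-e}[\hat d\,\ind_{\rm bad}].
\]

\emph{Summing the jumps.} Use \eqref{eq:mecke} from right to left, and then Lemma~\ref{lem:resampling} to replace the resampled tree by $T$. This gives
\[
 \E\sum_{e\in N}(1-R_e)(\Delta'_e\wedge\Delta_e'^2)\le C\Lambda^{-b}+4\Lambda^b\lambda\,\E\sum_{i,j}\omega(i,j)\hat d(i,j)\ind_{\rm bad}.
\]
By (T2) and \eqref{eq:heat}, the pairs with $\hat d>\Lambda^b$ contribute at most $C\Lambda^{1+b}\exp(-c\Lambda^{2b})$. By Proposition~\ref{prop:good}, the other bad pairs contribute at most
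\[
 C\Lambda^{2b}\lambda n^{5/2}L^{-(\kappa+c_2)m}\sum_{D>\Lambda^{-2b}\sqrt n}D^{-2-d/2}
 \le C\Lambda^{1+(d+4)b-(1/\kappa-3b)(\kappa+c_2)}.
\]
The exponent tends to $-c_2/\kappa$ as $b\to0$. Fixing $b$ small proves \eqref{eq:derivative}.

\emph{Conclusion.} At $\lambda=\log^2n$, with probability tending to one, every contact $e$ has multiplicity $(1+o(1))\lambda\omega(e)$, uniformly in $e$. Thus $Y_{\log^2n}-Q_n(f)\to0$ in probability. Integrating \eqref{eq:derivative} gives $\E e^{-Y_\lambda}-\E e^{-Q_n(f)}\le C\Lambda^{-c}+o(1)$ for fixed large $\Lambda$. With $V=Y_\lambda-Q_n(f)$, \eqref{eq:super} then yields
\[
 \E\big[e^{-Q_n(f)}(e^{-V}-1+V)\big]\le C\Lambda^{-c}+o(1).
\]
Since $Q_n(f)$ is tight, the proposition follows.
\end{proof}

\subsection{The limit at fixed intensity}
Retain each added edge $\{i,j\}$ of $N_\lambda$ with probability $\chi(\hat d(i,j)/\eta)$. Define $Y_{\lambda,\eta}\ge Y_\lambda$ from the resulting multigraph.

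\begin{lemma}[Short cycles]\label{lem:short}
For fixed $\Lambda$, we have $Y_{\lambda,\eta}-Y_\lambda\to0$ in probability as $n\to\infty$ and then $\eta\to0$.
\end{lemma}
\begin{proof}
Let $E_\rho$ be the set of edges of $N=N_\lambda$ that lie on a cycle of spatial diameter at most $\rho n^{1/4}$. It is determined by $(x,N)$. Obtain $N'$ from $N$ by deleting $E_\rho\setminus T$, and obtain $N''$ from $N'$ by contracting $T\cap E_\rho$. Given $(x,N,T\cap E_\rho)$, the rest of $T$ is a uniform spanning tree of $N''$. By \eqref{eq:cut},
\[
 \E[q_{N''}(\alpha)\mid x,N]=\int\alpha(K)^2\ind_{\{\text{some edge outside $E_\rho$ leaves $K$}\}}\,d\nu_N\le q_N(\alpha).
\]
The mean of the tree flow given $(x,N,T\cap E_\rho)$ is a flow in $N'$ with divergence $\alpha$. Outside $E_\rho$ it is the current of $N''$. On $T\cap E_\rho$ we bound its square by Jensen's inequality. Hence
\[
 0\le\E[q_{N'}(\alpha)-q_N(\alpha)]\le\E\sum_{g\in T\cap E_\rho}m_g^2\le\lambda\,\E\sum_{g\in T}m_gA_g(\rho).
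\]
The last step holds because a cycle through $g$ uses an added edge across the cut at $g$. By Lemma~\ref{lem:meancut}, the right side times $\Lambda/\sqrt n$ is at most $C\Lambda^2\sqrt\rho$. For fixed $\rho$ and small $\eta$, (S1) shows that with high probability all added edges with $\hat d\le\eta$ belong to $E_\rho$. On this event $Y_{\lambda,\eta}\le\Lambda n^{-1/2}q_{N'}(\alpha)$ by Rayleigh monotonicity.
\end{proof}

For the rest of this section, use a coupling in which $\cS_n\to\cS$ almost surely. Let $I_n$ be the measure on $[0,1]^2$ that spreads mass $\varsigma n^{-\kappa/2}\omega(i,j)$ uniformly over the square representing $(i,j)$. Let $g_\delta$ be the centered Gaussian density with covariance $\delta I_d$.

\begin{lemma}[Intersection measure]\label{lem:intersection}
There is a measure $I$ on $\{\sd>0\}$ such that, for every $\eta>0$, weakly in probability,
\[
 \lim_{n\to\infty}\chi(\hat d/\eta)I_n=\lim_{\delta\to0}\chi(\sd/\eta)\,g_\delta(W_s-W_t)\,ds\,dt=\chi(\sd/\eta)I.
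\]
\end{lemma}
\begin{proof}
Define $I_n^\delta$ like $I_n$, with $p$ replaced by $p_m$, where $m=\lceil\delta\sqrt n\rceil$. By the local central limit theorem, its density converges uniformly to $g_\delta(W_s-W_t)$ off the diagonal. Let $\varphi=\psi\,\chi(\hat d/\eta)$ with $\psi$ continuous on $[0,1]^2$. It suffices to show that
\begin{equation}\label{eq:L2}
 \lim_{\delta\to0}\limsup_n\E\big[(I_n(\varphi)-I_n^\delta(\varphi))^2\big]=0.
\end{equation}
Condition on the ordered tree and expand the square over pairs $(i,j)$ and $(k,l)$. Suppose that their paths share $w$ edges and have $u$ and $v$ further edges. The four terms in the expansion are
\[
 \pm\sum_zp_{u+a}(z)p_{v+a'}(z)p_w(z),\qquad a,a'\in\{1,m\}.
\]
Fix $\varepsilon<\eta/2$. If $u+v\le\varepsilon\sqrt n$, the paths overlap, and $u+v=d_T(i,k)+d_T(j,l)$ after possibly exchanging $k$ and $l$. By (T2), the mean number of such quadruples with $u+v=\sigma$ is at most $Cn^2(1+\sigma)^3$. By \eqref{eq:three}, their total contribution is at most
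\[
 C_{\eta,\psi}\,n^{-\kappa}n^{2-d/4}\sum_{\sigma\le\varepsilon\sqrt n}(1+\sigma)^{3-d/2}\le C_{\eta,\psi}\,\varepsilon^\kappa+o(1).
\]
For all other quadruples, the two largest of $u,v,w$ are at least $\varepsilon\sqrt n/2$. Put $(u',v',w')=(u+a,v+a',w)/\sqrt n$. The local central limit theorem gives, uniformly over these quadruples,
\[
 \varsigma^2n^{d/2}\sum_zp_{u+a}(z)p_{v+a'}(z)p_w(z)=(2\pi)^{-d}(u'v'+v'w'+w'u')^{-d/2}+o(1).
\]
The right side is uniformly continuous on this region. The four terms therefore cancel as $n\to\infty$ and then $\delta\to0$. Since $n^{4-\kappa-d/2}=1$, letting $\varepsilon\to0$ proves \eqref{eq:L2}.
\end{proof}

\begin{proposition}[Green forms]\label{prop:green}
Both $Q_n(f)$, as $n\to\infty$, and $\Lambda q_\Lambda(f)$, as $\Lambda\to\infty$, converge in probability to the same measurable function $Q(f)$ of $\cS$.
\end{proposition}
\begin{proof}
Given $(T,x)$, the retained added edges $(i_a,j_a)_{a\le k}$, oriented at random, form a Poisson process with intensity $\frac\Lambda2\chi(\hat d/\eta)I_n$. The flow on $T$ with divergence $\alpha'$ has energy $-\frac12\iint d_T\,d\alpha'd\alpha'$. The current of $\alpha$ through any edge is at most one in absolute value. By Thomson's principle,
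\[
 Y_{\lambda,\eta}=\Lambda\min_{z\in[-1,1]^k}\Big(-\frac12\iint\hat d\,d\alpha^n_z\,d\alpha^n_z+\frac{|z|^2}{\sqrt n}\Big),\qquad
 \alpha^n_z=\alpha-\sum_az_a(\delta_{i_a}-\delta_{j_a}).
\]
For fixed $\Lambda$ and $\eta$, Lemma~\ref{lem:intersection} shows that the conditional law of $Y_{\lambda,\eta}$ given $\cS_n$ converges in probability to the conditional law of $\Lambda q_{\Lambda,\eta}(f)$ given $\cS$. By Proposition~\ref{prop:thinning} and Lemma~\ref{lem:short}, the former law is close to the point mass at $Q_n(f)$, if we take $\Lambda$ large, then $\eta$ small, and then $n$ large. Hence $Q_n(f)$ is Cauchy in probability. For its limit $Q(f)$, the conditional law of $\Lambda q_\Lambda(f)$ given $\cS$ converges in probability to the point mass at $Q(f)$. This proves both remaining assertions.
\end{proof}

\section{Convergence of the walk}\label{sec:walk}
Two capacity estimates give tightness. The cut formula then turns convergence of Green forms into convergence of semigroups. All times are measured in units of $t_n$, and all spatial distances refer to $\hat x$. The rescaled walk has Dirichlet form $\cE_n=(t_n/n)\cE_H$ on $L^2(\mu_n)$.

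\subsection{Capacities and tightness}
For $\beta\ge0$ and $A\subset D\subset[n]$, put
\[
 \Cp_\beta^D(A)=\inf\{\cE_n(u)+\beta\mu_n(u^2):u=1\text{ on }A,\ u=0\text{ off }D\},\qquad\Cp_\beta=\Cp_\beta^{[n]}.
\]

\begin{lemma}[Separated sets]\label{lem:separated}
Let $C_n(r)$ be the maximum of $\Cp_0^D(A)$ over all $A$ and $D^c$ at spatial distance at least $r$. For fixed $r>0$, the sequence $C_n(r)$ is tight.
\end{lemma}
\begin{proof}
By (S1), (S2) and Lemma~\ref{lem:meancut}, we can choose $\eta,\delta,B$ so that the following event $\Omega$ has probability close to one for large $n$. Vertices at spatial distance at least $r$ have $\hat d\ge\eta$. Every $\hat d$-ball of radius $\eta/4$ has mass at least $\delta$. The set $F=\{g:m_g\ge\delta\}$ satisfies $\sum_{g\in F}A_g\le Bn^{(1+\kappa)/2}$.

Let $u(i)$ be the least number of edges of $F$ on a tree path from $i$ to $A$. On $\Omega$ we have $u\ge\eta\sqrt n/3$ on $D^c$. Let $\alpha$ be a probability measure on $A$ minus a probability measure on $D^c$. On $\Omega$,
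\[
 \eta^2n/9\le\alpha(u)^2\le\Big(\sum_{g\in F}|\alpha(K_g)|\Big)^2\le Bn^{(1+\kappa)/2}\sum_g\frac{\alpha(K_g)^2}{A_g}.
\]
Taking the expectation given $x$ shows that $(n/t_n)q_H(\alpha)\ge c\eta^2B^{-1}\PP(\Omega\mid x)$. The minimum of the left side over $\alpha$ is $1/\Cp_0^D(A)$.
\end{proof}

\begin{lemma}[Capacity of tree paths]\label{lem:paths}
Fix $\eta,B>0$. The probability that some path $\gamma\subset T$ of length at least $\eta\sqrt n$ has $\Cp_\beta(\gamma)<B$ tends to zero as $n\to\infty$ and then $\beta\to\infty$.
\end{lemma}
\begin{proof}
\emph{One segment.} Consider $\ell$ consecutive spine vertices of an arm, and let $V$ be the union of their bushes. Let $\cE_V$ be the energy of the induced graph on $V$, and put
\[
 \mathcal W=\sup\Big\{\Big(\sum_{y\in V}u(y)\Big)^2\Big/\cE_V(u):u=0\text{ on the spine}\Big\}.
\]
Label $V$ at random, and condition on the spine and on all positions. As in Lemma~\ref{lem:resampling}, the bushes form the weighted spanning tree of this graph with the spine contracted. By \eqref{eq:cut}, $\mathcal W$ is the conditional mean of $\sum_g|V_g|^2/\omega(V_g,V\setminus V_g)$. The sum is over the edges of the bushes, and $V_g$ is the side of $g$ away from the spine.

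Fix $B_1$, and sum over the edges $g$ attached at height $h$ with $|V_g|=k$. Their mean number is at most $C\ell k^{-3/2}$. Seen from $g$, the set $V\setminus V_g$ contains at least $h+\ell/2$ bushes of an arm independent of $V_g$. Apply \eqref{eq:reciprocal} using only the first $\ell/4$ of them. By (T1), $h$ of the others all have size at most $B_1\ell^2$ with probability at most $e^{-c'h/\ell}$. With constants depending on $B_1$, we get
\[
 \bE[\mathcal W;|V|\le B_1\ell^2]\le C'\ell\sum_{h\ge0}e^{-c'h/\ell}\sum_{k\le B_1\ell^2}k^{-3/2}k^{2-\kappa/2}\le C'\ell^{5-\kappa}.
\]
By (T1), $|V|/\ell^2$ and its reciprocal are tight. So for each $\varepsilon>0$ there is $B_2$ such that, for large $\ell$, with probability at least $1-\varepsilon$,
\[
 |V|\ge\ell^2/B_2\quad\text{and}\quad\mathcal W\le B_2\ell^{5-\kappa}.
\]
Call such a segment \emph{regular}. Let $u=1$ on its spine. Either the average of $u$ on $V$ is at least $1/2$, or $\cE_V(u)\ge|V|^2/(4\mathcal W)$. For $\ell=\lfloor\rho\sqrt n\rfloor$, a regular segment therefore contributes at least $c_\varepsilon(\beta\rho^2\wedge\rho^{\kappa-1})$ to $\cE_n(u)+\beta\mu_n(u^2)$.

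\emph{All long paths.} By (S2), we can choose $k$ so that, with probability close to one, $k$ uniform vertices form an $\eta/4$-net for $\hat d$ and the $\hat d$-diameter is at most $k$. Every $\gamma$ as in the statement then shares an arc of length at least $\eta\sqrt n/2$ with a path between two of these vertices. Divide each of these paths into consecutive segments of $\ell$ vertices. By Lemma~\ref{lem:uncondition}, the paths with length in $[\eta\sqrt n/2,k\sqrt n]$ contain on average at most $C_{\eta,k}\varepsilon/\rho$ irregular segments. For small $\varepsilon$, with probability close to one they contain at most $\eta/(8\rho)$.

For small $\rho$, every $\gamma$ then contains at least $\eta/(4\rho)$ regular segments with disjoint sets $V$. For $\beta\ge\rho^{\kappa-3}$ this gives $\Cp_\beta(\gamma)\ge c_\varepsilon\eta\rho^{\kappa-2}$. Since $\kappa<2$, this exceeds $B$ when $\rho$ is small.
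\end{proof}

Let $\tau_r$ be the first time the walk is at spatial distance at least $r$ from its starting point. Let $E_i$ denote expectation for the walk on $H$ started at $i$.

\begin{proposition}[Exit times]\label{prop:exit}
For every $r>0$, $\max_iE_i[e^{-\beta\tau_r}]\to0$ in probability as $n\to\infty$ and then $\beta\to\infty$.
\end{proposition}
\begin{proof}
Condition on $x$, fix $i$, and put $D=\{j:|\hat x_j-\hat x_i|<r\}$. We may assume $D\ne[n]$. Let $G_\beta$ be the inverse of the matrix of $\cE_n(u)+\beta\mu_n(u^2)$ on functions vanishing off $D$. Let $\gamma$ be the loop erasure of the walk stopped at $\tau_r$. For the walk killed at rate $\beta$, the probability of surviving and producing a given loop erasure is a factor independent of $\beta$ times $\det G_\beta|_{\gamma\cap D}$; see \cite[Section~9.5]{LL}. Hence
\[
 E_i[e^{-\beta\tau_r}\mid\gamma]=\frac{\det G_\beta|_{\gamma\cap D}}{\det G_0|_{\gamma\cap D}}
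 \le\frac{\langle\sigma,G_\beta\sigma\rangle}{\langle\sigma,G_0\sigma\rangle}
\]
for every nonzero vector $\sigma$ supported on $\gamma\cap D$. The inequality holds because $0<G_\beta\le G_0$ as quadratic forms. All their relative eigenvalues lie in $(0,1]$, so the product is at most the smallest one.

Let $\gamma_1$ be the part of $\gamma$ before it first reaches distance $r/2$. The minimum of $\langle\sigma,G_\beta\sigma\rangle$ over probability measures on $\gamma_1$ is $1/\Cp^D_\beta(\gamma_1)$, and the same holds with $\beta=0$. Choosing the minimizer for $\beta$ gives
\[
 E_i[e^{-\beta\tau_r}\mid\gamma]\le\frac{\Cp_0^D(\gamma_1)}{\Cp^D_\beta(\gamma_1)}\le\frac{C_n(r/2)}{\Cp_\beta(\gamma_1)}.
\]
By Wilson's algorithm, $\gamma$ is a branch of the weighted spanning tree of $H$ with $D^c$ wired. Wiring stochastically decreases the edge set \cite[Theorem~6.2]{Lyons}, so we may couple $\gamma$ to be a path of $T$. For large $n$, the path $\gamma_1$ has spatial diameter at least $r/3$. Thus, for every $B$ and uniformly in $i$,
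\[
 E_i[e^{-\beta\tau_r}]\le\frac{C_n(r/2)}B+\PP\big(\text{a path of $T$ with spatial diameter}\ge r/3\text{ has }\Cp_\beta<B\bigm|x\big).
\]
Apply (S1) and Lemmas~\ref{lem:separated} and~\ref{lem:paths}.
\end{proof}

\subsection{Resolvents and the limiting process}
For $h:[n]\to\R$, let $\alpha_h=(h-\mu_n(h))/n$. Let $\mathcal G_nh$ be the Green operator of the rescaled walk applied to $h-\mu_n(h)$. By Lemma~\ref{lem:cut}, it is the centered version of
\begin{equation}\label{eq:operator}
 \frac n{t_n}\E\Big[\sum_g\frac{\alpha_h(K_g)}{A_g}\ind_{K_g}\Bigm|x\Big].
\end{equation}
Write $Q_n(h,h')=\mu_n(h\,\mathcal G_nh')$. Put
\[
 \bar w_n=\E\Big[\sum_gw_g\Bigm|x\Big],\qquad \bar w_n(\delta)=\E\Big[\sum_gw_g\ind_{\{m_g\le\delta\}}\Bigm|x\Big].
\]
If $|h|,|h'|\le1$, then $|\alpha_h(K_g)|\le2(m_g\wedge\mu_n(|h|))$. Therefore
\begin{equation}\label{eq:equicontinuity}
 |Q_n(h,h')|\le4\bar w_n(\delta)+4\delta^{-1}\bar w_n\,\mu_n(|h|).
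\end{equation}

\begin{lemma}[Compactness]\label{lem:compact}
For every $\varepsilon>0$ there are random variables $e_n,B_n$ with $\limsup_n\E e_n\le\varepsilon$ and $\sup_n\E B_n<\infty$, with the following property. For every $h$ with $|h|\le1$, some function $F$ on $\R^d$ with supremum norm and Lipschitz constant at most $B_n$ satisfies $\mu_n(|\mathcal G_nh-F\circ\hat x|)\le e_n$.
\end{lemma}
\begin{proof}
In \eqref{eq:operator}, discard the terms with $m_g\le\delta$. This costs at most $2\bar w_n(\delta)$ in $L^1(\mu_n)$. In the other terms the coefficient of $\ind_{K_g}$ is at most $2w_g/\delta$ in absolute value. Replace $\ind_{K_g}$ by $F_g\circ\hat x$, where
\[
 F_g(z)=1\wedge\rho^{-1}\operatorname{dist}\big(z,\{\hat x_j:j\notin K_g\}\big).
\]
The two functions differ only at vertices of $K_g$ within spatial distance $\rho$ of $K_g^c$. For any $\eta$, such a vertex is either within $\hat d$-distance $\eta$ of $g$ or is counted in (S3). By (S1) and (S3), the variable $\zeta=\max_g\mu_n(|\ind_{K_g}-F_g\circ\hat x|)$ tends to zero in probability as $n\to\infty$ and then $\rho\to0$.

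The replacement costs at most $2\delta^{-1}\E[\zeta\sum_gw_g\mid x]$, whose mean is small by the uniform integrability in Corollary~\ref{cor:cuts}. For $\rho\le1$, the resulting function has supremum norm and Lipschitz constant at most $2\bar w_n/(\delta\rho)$. Centering at most doubles these bounds. Choose $\delta$ using \eqref{eq:UI}, and then choose $\rho$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:green}]
Start with any subsequence. By tightness and Skorokhod representation, we may pass to a further subsequence along which a countable list of variables converges almost surely. The list consists of $\cS_n$, the values $Q_n(f)$ on a countable dense rational vector subspace of $C_c(\R^d)$, the variable $\bar w_n$, and the variables $\bar w_n(\delta)$, $e_n$, $B_n$ and $\max_iE_ie^{-\beta\tau_r}$ for rational values of their parameters. By Proposition~\ref{prop:green}, the limit of $Q_n(f)$ is the function $Q(f)$ of $\cS$. By \eqref{eq:UI}, Lemma~\ref{lem:compact} and Proposition~\ref{prop:exit}, the limits of the three error variables tend to zero almost surely along suitable sequences of parameters. Fix such an outcome. We show that $P_n$ converges to a law determined by $(\mu,Q)$.

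\emph{Convergence of functions.} We use a version of the strong convergence in \cite{KS}. Write $h_n\to h$ if the $h_n$ are uniformly bounded and, for each $\varepsilon>0$, some $F\in C_c(\R^d)$ satisfies $\mu(|h-F|)<\varepsilon$ and $\limsup_n\mu_n(|h_n-F\circ\hat x|)<\varepsilon$. Every bounded measurable $h$ is such a limit. This convergence preserves sums, products and integrals. By polarization and \eqref{eq:equicontinuity}, $Q$ extends uniquely to a nonnegative bilinear form on $L^\infty(\mu)$ that is continuous under bounded convergence in $L^1(\mu)$. Moreover, $Q_n(h_n,h_n')\to Q(h,h')$ whenever $h_n\to h$ and $h_n'\to h'$.

\emph{Resolvents.} Let $U^n_\beta$ be the resolvent of the rescaled walk. Let $h_n\to h$ and $v_n=U_\beta^nh_n$. The $v_n$ are uniformly bounded, and
\[
 v_n=\mu_n(h_n)/\beta+\mathcal G_n(h_n-\beta v_n).
\]
By Lemma~\ref{lem:compact}, the Arzel\`a--Ascoli theorem and a diagonal argument, every subsequence of $(v_n)$ has a convergent subsequence. Any limit $v$ satisfies
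\begin{equation}\label{eq:resolvent}
 \mu(\varphi v)=\mu(\varphi)\mu(h)/\beta+Q(\varphi,h-\beta v)\qquad(\varphi\in L^\infty(\mu)).
\end{equation}
The difference $u$ of two bounded solutions satisfies $\mu(u^2)=-\beta Q(u,u)\le0$. So the solution is unique. Call it $U_\beta h$; then $v_n\to U_\beta h$.

The operators $\beta U_\beta$ inherit symmetry, positivity, the identity $\beta U_\beta1=1$ and the resolvent equation. For bounded Lipschitz $F$,
\[
 \|\beta U^n_\beta(F\circ\hat x)-F\circ\hat x\|_\infty\le r\operatorname{Lip}(F)+2\|F\|_\infty\max_iE_ie^{-\beta\tau_r}.
\]
Hence $\beta U_\beta$ tends strongly to the identity on $L^2(\mu)$. It follows that $(U_\beta)$ is the resolvent of a strongly continuous symmetric Markov semigroup $(\mathcal P_t)$, determined by $(\mu,Q)$.

\emph{Paths.} For $t>0$, each semigroup is obtained from its resolvent at $\beta=1$ by applying the continuous function $y\mapsto e^{-t(1/y-1)}$ on $[0,1]$. Polynomial approximation gives $\mathcal P^n_th_n\to\mathcal P_th$, where $\mathcal P^n_t$ is the discrete semigroup. Thus the finite-dimensional distributions of $P_n$ converge to those of the stationary Markov process with semigroup $(\mathcal P_t)$.

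The paths stay in a bounded set. From any vertex, the event $\tau_r\le1/\beta$ has probability at most $e\max_iE_ie^{-\beta\tau_r}$. The strong Markov property and Aldous's criterion give tightness of $P_n$. The jumps have size $O(n^{-1/4})$, so the limit $P$ is supported on continuous paths. It is the same function of $\cS$ for every subsequence, and it does not depend on $p$. This proves the joint convergence in both theorems.

\emph{Ergodicity and the Green form.} If a bounded $h$ is invariant, then $h=\beta U_\beta h$, and \eqref{eq:resolvent} shows that $h$ is constant. So the process is ergodic. For $h=f-\mu(f)$, it follows that $\beta U_\beta h\to0$ boundedly in $L^2(\mu)$ as $\beta\to0$. Taking $\varphi=h$ in \eqref{eq:resolvent} gives $\mu(h\,U_\beta h)\to Q(f)$, which is \eqref{eq:greenlimit}.
\end{proof}

\section{Open questions}\label{sec:questions}
\begin{enumerate}[leftmargin=*]
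\item Does the walk on the induced spanning forest component of \cite{LPS,LLP} converge to the infinite-volume version of $Z$? Lemmas~\ref{lem:cut} and~\ref{lem:exchange} hold on any finite graph. One would need forest versions of the contact estimates of Section~\ref{sec:contacts}, and joint convergence of the component and its contacts.
\item Is $Z$, up to a linear time change, also the limit for the trace with unit conductances and for other offspring laws? In those models the genealogy is not a weighted spanning tree of the graph.
\item Is $P$ a function of $\mu$ alone, rather than of the whole snake?
\item Does $Z$ have a Feller version, defined from every point of the support of $\mu$? Does its heat kernel have the exponent $4/(d-2)$ found in \cite{LLP} for the discrete walk?
\end{enumerate}

\end{document}
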